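# Sharp Euclidean Distortion Bounds under a Lower Curvature Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

Bourgain's theorem embeds every $n$-point metric space into Hilbert space with distortion $O(\log n)$. We determine how much this improves when the points lie in a space of curvature bounded below. Any $n$ points of diameter at most $D$ in an Alexandrov space of curvature at least $\kappa\le 0$, of any dimension, embed with distortion $O(\sqrt{\zeta\log n})$. Here $\zeta=\sqrt{|\kappa|}D/\tanh(\sqrt{|\kappa|}D)$ is the factor that appears in the convergence rates of geodesically convex optimization. We prove a matching lower bound whenever $\zeta\le\log n$, and beyond that range Bourgain's bound is optimal. In particular, the answer for nonnegative curvature, and for the quadratic Wasserstein space, is $\Theta(\sqrt{\log n})$. The proof combines a one-sided law of cosines with an entropy estimate for random walks. It also gives distortion $O(\sqrt{\log n})$ in every space of Markov type 2, and $O(\sqrt{p\log n})$ in $L_p$ for $p>2$.

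## 1 Introduction

Many algorithms for data analysis expect Euclidean input, whereas probability distributions, covariance matrices and shapes are naturally compared by non-Euclidean distances. Representing such data by vectors changes the distances, and one would like to know by how much. The underlying spaces often have very large or infinite dimension, but many of them have *curvature bounded below*. This paper determines what that property alone guarantees.

To be precise, the *Euclidean distortion* $c_2(X)$ of a finite metric space $(X,d)$ is the least $\alpha$ for which some map $F$ into Hilbert space satisfies
$$
d(x,y)\le \|F(x)-F(y)\|\le \alpha\, d(x,y)\qquad\text{for all }x,y\in X. \tag{1}
$$
We ask for the largest value of $c_2(X)$ when $X$ has at most $n$ points, has diameter at most $D$, and lies in an Alexandrov space of curvature at least $\kappa$.

Our starting point comes from optimization. Zhang and Sra (2016) showed that in such a space, a geodesic triangle with sides $a,b,c$ and angle $A$ opposite $a$ satisfies
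$$
a^2\le \zeta(\kappa,c)\,b^2+c^2-2bc\cos A,\qquad \zeta(\kappa,c)=\frac{\sqrt{|\kappa|}\,c}{\tanh(\sqrt{|\kappa|}\,c)}, \tag{2}
$$
where $\zeta=1$ if $\kappa c=0$. Their idea is to turn the hyperbolic law of cosines into an inequality of Euclidean shape, which can then be summed along the iterates of a gradient method. We apply this idea to random walks. The same factor $\zeta$ turns out to govern the distortion, from above and from below.

### 1.1 Related work and motivating examples

Bourgain (1985) proved that $c_2(X)=O(\log n)$ for all $X$, and expanders show that this is optimal (Linial et al., 1995). For subsets of $L_1$, Arora et al. (2008) obtained $O(\sqrt{\log n}\log\log n)$, and Chang et al. (2024) obtained the sharp bound $O(\sqrt{\log n})$. For $L_p$ with $p>2$, Naor and Ren (2025) proved the bound $p^3(\log n)^{1/2+o(1)}$; see also Krauthgamer et al. (2025).

A central example of nonnegative curvature is the Wasserstein space $\mathcal P_2(\mathbb R^k)$ (Ambrosio et al., 2008). The work closest to our question is that of Andoni, Naor and Neiman (2018). They showed that the square root of every finite metric embeds almost isometrically into $\mathcal P_2(\mathbb R^3)$, so that distortion $\Omega(\sqrt{\log n})$ can be necessary under nonnegative curvature. This leaves a gap between $\sqrt{\log n}$ and $\log n$. Bounds in terms of the dimension are known for flat tori (Haviv and Regev, 2013; Agarwal et al., 2020) and for balls in finite-dimensional Alexandrov spaces (Zolotov, 2019). We know of no earlier dimension-free bound that improves on Bourgain's, even for $\kappa=0$.

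Negative lower bounds arise for hyperbolic manifolds and for positive definite matrices with the affine-invariant metric. In this case the diameter must enter, because hyperbolic surfaces can resemble expanders at large scales.

Random walks enter through Markov type, introduced by Ball (1992). Naor et al. (2006) proved that $L_p$ has Markov type 2 for $2\le p<\infty$, and Ohta (2009) proved the same for nonnegatively curved spaces. Naor (2014) used Markov type to study spectral gaps and embeddings that preserve distances on average. Ding et al. (2013) deduced Markov type 2 from the existence of good embeddings at each scale. Our argument runs in the opposite direction, and it controls every pair of points.

### 1.2 Contributions

Our results are as follows (see also Table 1).

- We give a symmetric counterpart of (2) (Lemma 4). It bounds the speed of every stationary reversible random walk in a space of curvature bounded below (Corollary 6).
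- We prove that an $n$-point space with Markov type 2 constant $M$ has Euclidean distortion $O(M\sqrt{\log n})$ (Theorem 11).
- We settle the question above for all $n$, $\kappa\le0$ and $D$. Up to universal constant factors, the worst-case distortion is
$$\sqrt{\min\{\zeta(\kappa,D),\,\log n\}\cdot\log n}$$
(Theorems 12 and 14). Flat and hyperbolic manifolds already attain it.

| Ambient space | Earlier upper bound | Our upper bound | Optimal? | Result |
|---|---|---|---|---|
| curvature $\ge0$ | $O(\log n)$ | $O(\sqrt{\log n})$ | yes | 12, 14 |
| curvature $\ge\kappa$ | $O(\log n)$ | $O(\sqrt{\zeta\log n})$ | yes, if $\zeta\le\log n$ | 12, 14 |
| $\mathcal P_2(\mathbb R^k)$ | $O(\log n)$ | $O(\sqrt{\log n})$ | yes, if $k\ge3$ | 13 |
| $L_p$, $2<p<\infty$ | $p^3(\log n)^{1/2+o(1)}$ | $O(\sqrt{p\log n})$ | not determined here | 13 |

**Table 1: Summary of results.** Distortion of $n$-point subsets, with $\zeta=\zeta(\kappa,D)$ and $D$ the diameter of the subset. The earlier bounds are the best known to us.

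## 2 Background

We first collect the facts from geometry and probability that the proofs use. Throughout, $X$ is a metric space with $n\ge2$ points, and $B(x,r)$ is the closed ball in $X$. Sums over $x,y$ run over ordered pairs. Logarithms are natural unless a base is shown, and all implied constants are universal.

### 2.1 Metric Geometry

Geodesics are understood to be shortest paths. We fix $\kappa\le 0$ and write $\lambda=\sqrt{|\kappa|}$.

**Definition 1 (Curvature at least $\kappa$).** A complete geodesic space is an *Alexandrov space of curvature at least $\kappa$* if the following holds in every geodesic triangle. The distance from a vertex to a point on the opposite side is at least the corresponding distance in a triangle with the same side lengths in the plane of constant curvature $\kappa$.

Infinite dimension is allowed. Every complete Riemannian manifold with sectional curvature at least $\kappa$ is an example. Two geodesics that leave a common point have a well-defined angle, and we need two standard facts about it.

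The first is hinge comparison (Burago et al., 1992). If the geodesics have lengths $b,c$ and angle $A$, then the distance $a$ between their far ends satisfies
$$
\cosh\lambda a\le\cosh\lambda b\,\cosh\lambda c-\sinh\lambda b\,\sinh\lambda c\,\cos A \tag{3}
$$
when $\kappa<0$, and $a^2\le b^2+c^2-2bc\cos A$ when $\kappa=0$.

The second is the inequality of Lang and Schroeder (1997) and Sturm (1999). If finitely many geodesics leave one point with pairwise angles $A_{ij}$, then
$$
\sum_{i,j}s_is_j\cos A_{ij}\ge0\qquad\text{for all }s_i\ge0. \tag{4}
$$
On a manifold, the left side is the squared norm of a tangent vector.

### 2.2 Random Walks on a Finite Metric Space

Let $\pi$ be a strictly positive probability vector on $X$, and let $w(x,y)=w(y,x)\ge0$ be weights. Put
$$
(\mathcal Lf)(x)=\frac1{\pi(x)}\sum_y w(x,y)\big(f(y)-f(x)\big),\qquad P_t=e^{t\mathcal L}.
$$
The matrix $P_t$ is stochastic, and $\pi(x)P_t(x,y)$ is symmetric in $x$ and $y$. For $x\ne y$ we have $\pi(x)P_t(x,y)/t\to w(x,y)$ as $t\to0$.

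**Definition 2 (Markov constant).** $M(X)$ is the least $M$ such that, for all $\pi$, $w$ and $t>0$,
$$
\sum_{x,y}\pi(x)P_t(x,y)\,d(x,y)^2\le M^2\,t\sum_{x,y}w(x,y)\,d(x,y)^2. \tag{5}
$$

Letting $t\to0$ shows that $M(X)\ge1$.

This is a continuous-time form of the Markov type 2 constant $M_2$. The latter is the least constant with $\mathbb E\,d(Z_m,Z_0)^2\le M_2^2\,m\,\mathbb E\,d(Z_1,Z_0)^2$ for all $m$ and all stationary reversible finite Markov chains mapped into the space. We have $M(X)\le M_2(Y)$ whenever $X\subseteq Y$. Indeed, $Q=I+\mathcal L/\nu$ is stochastic for large $\nu$, and $P_t$ is the average of $Q^m$ over a Poisson variable $m$ of mean $\nu t$.

We will observe random walks only through the colors of the points they visit.

**Definition 3 (Split pair).** A coloring of $X$ *splits the pair $(x,y)$ at radius $r$* if no color occurs in both $B(x,r)$ and $B(y,r)$.

## 3 Distortion of Euclidean Embeddings

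The plan is to represent a point $x$ by the square root of the distribution of a random walk started at $x$. If the walk is slow, distant points receive nearly orthogonal vectors. If it gains entropy slowly, nearby points receive similar vectors. There are two obstacles.

- **The curvature factor compounds.** We bound the speed of a walk by comparing times $t$ and $2t$. Used directly, (2) lets the mean squared displacement grow by a factor $1+\zeta$ at each doubling. We need the factor 2, since the number of doublings is unbounded.
- **Separate scales are too expensive.** A walk can gain entropy $\log n$, which costs a factor $\sqrt{\log n}$ at a single distance scale. Combining the scales naively costs at least another such factor, and nothing is gained over Bourgain's bound.

Section 3.1 removes the first obstacle by moving $\zeta$ into the cross term. Section 3.2 removes the second by charging entropy only to the local growth of $X$.

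### 3.1 Symmetric Trigonometric Distance Bound

We replace the squared distance by
$$
\varphi(r)=\int_0^r\frac{2s}{\zeta(\kappa,s)}\,ds=
\begin{cases}2\lambda^{-2}\log\cosh\lambda r,&\kappa<0,\\ r^2,&\kappa=0.\end{cases}
$$
Since $\zeta(\kappa,\cdot)$ is nondecreasing and at least 1,
$$
\frac{r^2}{\zeta(\kappa,r)}\le\varphi(r)\le r^2. \tag{6}
$$
Moreover, $\varphi(r)/r^2=\int_0^1 2s\,\zeta(\kappa,sr)^{-1}ds$ is nonincreasing. Hence $\sqrt\varphi$ is increasing and subadditive, and $\sqrt{\varphi\circ d}$ is a metric.

**Lemma 4.** *In an Alexandrov space of curvature at least $\kappa$, let two geodesics of lengths $b,c$ leave a point at angle $A$, and let $a$ be the distance between their far ends. Then*
$$
\varphi(a)\le\varphi(b)+\varphi(c)-2\,\frac{b}{\zeta(\kappa,b)}\,\frac{c}{\zeta(\kappa,c)}\,\cos A. \tag{7}
$$

*Proof.* For $\kappa=0$ this is hinge comparison. For $\kappa<0$, write (3) as
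$$
\cosh\lambda a\le\cosh\lambda b\,\cosh\lambda c\,\big(1-\tanh\lambda b\,\tanh\lambda c\,\cos A\big).
$$
Take logarithms, use $\log(1-s)\le-s$, and multiply by $2\lambda^{-2}$. Since $\lambda^{-1}\tanh\lambda b=b/\zeta(\kappa,b)$, this gives (7). ∎

**Remark 5.** In Euclidean space, both (2) and (7) are the law of cosines. Inequality (2) keeps the cross term exact, as is needed when that term is a gradient pairing. Inequality (7) instead keeps the coefficients of the other two terms equal to one. The function $\log\cosh d$ is classical as a kernel of negative type on hyperbolic space (Faraut and Harzallah, 1974). In the spaces considered here it need not be of negative type.

For $\kappa=0$, the following doubling argument is that of Ohta (2009).

**Corollary 6.** *Let $X$ be a finite subset of an Alexandrov space of curvature at least $\kappa$. Then the metric space $(X,\sqrt{\varphi\circ d})$ has Markov constant 1.*

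*Proof.* Fix $x\in X$, and choose a geodesic from $x$ to every other point of $X$. Apply (7) to the geodesics ending at $y$ and $z$. If $y=x$ or $z=x$, it holds trivially with cross term zero. Multiply by $P_t(x,y)P_t(x,z)$ and sum over $y,z$. The cross terms have a nonpositive total, by (4) with $s_y=P_t(x,y)\,d(x,y)/\zeta(\kappa,d(x,y))$. Therefore
$$
\sum_{y,z}P_t(x,y)P_t(x,z)\,\varphi(d(y,z))\le2\sum_yP_t(x,y)\,\varphi(d(x,y)).
$$
Let $E(t)=\sum_{x,y}\pi(x)P_t(x,y)\varphi(d(x,y))$. By reversibility, $\sum_x\pi(x)P_t(x,y)P_t(x,z)=\pi(y)P_{2t}(y,z)$. Averaging the last display over $\pi$ thus gives $E(2t)\le2E(t)$. It follows that
$$
\frac{E(t)}t\le\lim_{j\to\infty}\frac{E(2^{-j}t)}{2^{-j}t}=\sum_{x,y}w(x,y)\,\varphi(d(x,y)).\qquad∎
$$

This is the only use of curvature in the upper bound.

### 3.2 Distortion Analysis

Until Theorem 12, $X$ is an arbitrary $n$-point metric space and $M=M(X)$. All maps take values in Hilbert spaces.

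**A single coloring.** The first theorem turns slow random walks into a Lipschitz map. The loss depends only on the number of colors.

**Theorem 7.** *Let $r>0$, and color $X$ with at most $q$ colors, where $q\ge2$. There is a 1-Lipschitz map $f$ on $X$ such that every pair $(x,y)$ split at radius $r$ satisfies*
$$
\|f(x)-f(y)\|\ge\frac{r}{5M\sqrt{\log q}}.
$$

*Proof.* Let $S$ be the set of split pairs, which we may assume nonempty. Put $\theta=r^2/(25M^2\log q)$.

*Step 1: duality.* Consider symmetric arrays $\delta$ indexed by pairs $x\neq y$. The arrays of the form $\|f(x)-f(y)\|^2$ make up a convex cone $K$. Let $U$ be the open convex set given by $\delta(x,y)<d(x,y)^2$ for all pairs and $\delta(x,y)>\theta$ on $S$. It is nonempty, because $d(x,y)^2>r^2>\theta$ on $S$. It suffices to show that $K$ meets $U$.

Suppose not. Then some nonzero symmetric linear functional is nonnegative on $K$ and nonpositive on $U$. Let $w$ and $v$ be the positive and negative parts of its coefficient array. Coordinates outside $S$ are unbounded below on $U$, so $v$ is supported on $S$. Taking the supremum over $U$ gives $\sum w\,d^2\le\theta\sum v$. In particular $v\ne0$, since otherwise $w=0$ too. Normalizing so that $\sum v=1$, we obtain
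$$
\sum_{x,y}w(x,y)\,d(x,y)^2\le\theta, \tag{8}
$$
$$
\sum_{x,y}v(x,y)\|f(x)-f(y)\|^2\le\sum_{x,y}w(x,y)\|f(x)-f(y)\|^2\quad\text{for every }f. \tag{9}
$$
We construct a map that violates (9).

*Step 2: entropy bounds the right side.* Let $\beta(x)=\sum_yv(x,y)$ and $\pi(x)=\frac12\beta(x)+\frac1{2n}$. Run the walk defined by $\pi$ and $w$. Let $u_t^i(x)$ be the probability that the walk started at $x$ is at a point of color $i$ at time $t$. Then $\partial_tu^i_t=\mathcal Lu^i_t$. Define
$$
f_t(x)=\Big(\sqrt{u^i_t(x)}\Big)_{i=1}^q,\qquad H(t)=-\sum_x\pi(x)\sum_iu^i_t(x)\log u^i_t(x).
$$
Each $f_t(x)$ is a unit vector. The function $H$ is continuous, $H(0)=0$, and $H\le\log q$.

On each connected component of the support of $w$, the function $u^i_t$ is either zero for all $t$ or positive for all $t>0$. Omitting the zero terms, we have for $t>0$
$$
\begin{aligned}
H'(t)&=\frac12\sum_i\sum_{x,y}w(x,y)\big(u^i_t(x)-u^i_t(y)\big)\big(\log u^i_t(x)-\log u^i_t(y)\big)\\
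&\ge2\sum_{x,y}w(x,y)\|f_t(x)-f_t(y)\|^2.
\end{aligned}
$$
The last step uses $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$, which is Cauchy–Schwarz applied to $\int_b^a s^{-1/2}ds$.

Set $T=r^2/(32M^2\theta)$. By the mean value theorem, some $t\in(0,T)$ satisfies
$$
\sum_{x,y}w(x,y)\|f_t(x)-f_t(y)\|^2\le\frac{\log q}{2T}=\frac{16}{25}. \tag{10}
$$

*Step 3: slowness bounds the left side.* For this $t$, let $e(x)=\sum_{z\notin B(x,r)}P_t(x,z)$. By Markov's inequality, (5) and (8),
$$
\sum_x\beta(x)e(x)\le2\sum_x\pi(x)e(x)\le\frac{2M^2T\theta}{r^2}=\frac1{16}.
$$
Let $(x,y)\in S$, and let $I$ be the set of colors in $B(x,r)$. Then $\sum_{i\notin I}u^i_t(x)\le e(x)$ and $\sum_{i\in I}u^i_t(y)\le e(y)$. Cauchy–Schwarz on $I$ and on its complement gives
$$\langle f_t(x),f_t(y)\rangle\le\sqrt{e(x)}+\sqrt{e(y)}.$$
By the symmetry of $v$ and Jensen's inequality,
$$
\sum_{x,y}v(x,y)\|f_t(x)-f_t(y)\|^2\ge2-4\sum_x\beta(x)\sqrt{e(x)}\ge1.
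$$
Together with (10), this contradicts (9). ∎

The duality in Step 1 is that of Linial et al. (1995). Square roots of Gaussian densities were used to embed flat tori by Haviv and Regev (2013) and Agarwal et al. (2020). Entropy increments were used to compare walks from neighboring points by Erschler and Karlsson (2010) and Benjamini et al. (2015). Here the dual solution itself supplies the walk, so no volume measure or symmetry is needed.

**A single scale.** We next replace $\log q$ by the local growth
$$
\gamma(x,r)=\log_2\frac{|B(x,50r)|}{|B(x,r/2)|}.
$$
This takes two elementary lemmas, proved in Appendix A. The second is a form of the gluing construction of Lee (2005).

**Lemma 8.** *For every $r>0$ there is a coloring $\chi_r:X\to\{1,2,\dots\}$ with the following properties.*

1. *Every pair with $16r\le d(x,y)\le32r$ is split at radius $r$.*
2. *For every $x$, all colors in $B(x,r)$ are at most $|B(x,49r)|/|B(x,r)|$.*

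**Lemma 9.** *Let $R:X\to[0,\infty)$ and the maps $f_j$, $j\in\mathbb Z$, be 1-Lipschitz. There is a 1-Lipschitz map $\psi$ such that, whenever $2^j\le R(x)\le2^{j+1}$, every $y\in X$ satisfies*
$$
\|\psi(x)-\psi(y)\|\ge\tfrac1{32}\min\big\{2^j,\ \|f_j(x)-f_j(y)\|\big\}.
$$

**Theorem 10.** *For every $r=2^k$ with $k\in\mathbb Z$, there is a 1-Lipschitz map $h_k$ on $X$ such that*
$$
\|h_k(x)-h_k(y)\|\ge\frac{r}{320\,M\sqrt{1+\gamma(x,r)}}\qquad\text{whenever }16r\le d(x,y)\le32r.
$$

*Proof.* The function
$$
R(x)=\max_{z\in X}\Big\{\frac{r}{2\sqrt{1+\gamma(z,r)}}-d(x,z)\Big\}
$$
is 1-Lipschitz and satisfies
$$
\frac r{2\sqrt{1+\gamma(x,r)}}\le R(x)\le\frac r2. \tag{11}
$$
Since $R(x)>0$, a maximizing $z$ has $d(x,z)\le r/2$. Hence $B(z,r/2)\subseteq B(x,r)$ and $B(x,49r)\subseteq B(z,50r)$, so
$$
1+\log_2\frac{|B(x,49r)|}{|B(x,r)|}\le1+\gamma(z,r)\le\frac{r^2}{4R(x)^2}. \tag{12}
$$
For $j\le k-1$, put $N_j=4^{k-j-1}$ and $q_j=2^{N_j}$. Let $f_j$ be the map given by Theorem 7 for the radius $r$ and the coloring $\min\{\chi_r,q_j\}$. For $j\ge k$ let $f_j=0$. Define $h_k$ by applying Lemma 9 to $R$ and these maps.

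Suppose that $16r\le d(x,y)\le32r$, and choose $j$ with $2^j\le R(x)<2^{j+1}$. Then $j\le k-1$ by (11). By (12) and Lemma 8, the values of $\chi_r$ on $B(x,r)$ are at most $q_j/2$. So the truncated coloring still splits $(x,y)$, and
$$
\|f_j(x)-f_j(y)\|\ge\frac r{5M\sqrt{N_j}}=\frac{2^{j+1}}{5M}.
$$
The last quantity is less than $2^j$. Lemma 9 therefore gives $\|h_k(x)-h_k(y)\|\ge R(x)/(160M)$, and (11) completes the proof. ∎

**All scales.** We combine the maps $h_k$ by measured descent (Krauthgamer et al., 2005), which indexes coordinates by the cardinality of a ball instead of its radius. A scale of growth $\gamma$ is then counted about $\gamma$ times, which cancels the loss in Theorem 10. Chang et al. (2024) used the same cancellation for metrics of negative type.

**Theorem 11.** *Every metric space $X$ with $n\ge2$ points satisfies $c_2(X)=O\big(M(X)\sqrt{\log n}\big)$.*

*Proof.* We build two maps, one for large growth and one for small growth.

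For each integer $1\le i\le\log_2n$, the function $R_i(x)=\min\{\rho:|B(x,\rho)|\ge2^i\}$ is 1-Lipschitz. For $s\in\{-1,0,\dots,5\}$, let $\psi_{i,s}$ be the map given by Lemma 9 for $R_i$ and $f_j=h_{j-s}$. The direct sum $\Psi=\bigoplus_{i,s}\psi_{i,s}$ is $\sqrt{7\log_2n}$-Lipschitz.

For $r=2^k$, let $d_r$ be the shortest-path pseudometric on the complete graph on $X$ with edge lengths $\max\{d-\frac r{2n},0\}$. A simple path has fewer than $n$ edges, so $d-r/2\le d_r\le d$. Put
$$
g_k(x)=\min\big\{r,\ d_r\big(x,\chi_r^{-1}(1)\big)\big\},\qquad G=(g_k)_{k\in\mathbb Z}.
$$
The set $\chi_r^{-1}(1)$ is nonempty by the construction in Appendix A. We have $|g_k(x)-g_k(y)|\le\min\{2^k,d(x,y)\}$, and the difference vanishes when $2^k\ge2n\,d(x,y)$. Thus $G$ takes values in $\ell_2$, and
$$
\|G(x)-G(y)\|^2\le\big(\tfrac43+1+\log_2(2n)\big)\,d(x,y)^2.
$$
So $F=\Psi\oplus G$ is $O(\sqrt{\log n})$-Lipschitz.

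Now fix $x\ne y$. Choose $r=2^k$ with $16r\le d(x,y)<32r$, and write $\gamma=\gamma(x,r)$.

Suppose first that $\gamma\ge1$. At least $\lfloor\gamma\rfloor$ integers $i$ satisfy $|B(x,r/2)|<2^i\le|B(x,50r)|$, and they all lie in $[1,\log_2n]$. For each of them $r/2<R_i(x)\le50r$. Hence $2^{k+s}\le R_i(x)\le2^{k+s+1}$ for some $s\in\{-1,\dots,5\}$. Lemma 9 and Theorem 10 give
$$
\|\psi_{i,s}(x)-\psi_{i,s}(y)\|\ge\frac{r}{10240\,M\sqrt{1+\gamma}}.
$$
Since $\lfloor\gamma\rfloor\ge(1+\gamma)/3$, summing the squares over $i$ yields $\|\Psi(x)-\Psi(y)\|\ge r/(10240\sqrt3\,M)$.

Suppose instead that $\gamma<1$. By Lemma 8, the point $x$ has color 1 and no point of $B(y,r)$ does. Hence $g_k(x)=0$ and $g_k(y)\ge r/2$.

In both cases $\|F(x)-F(y)\|=\Omega(d(x,y)/M)$. Rescaling $F$ gives (1). ∎

**Spaces of curvature bounded below.** We can now prove the main upper bound. Each pair pays only for the curvature factor at its own distance.

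**Theorem 12.** *There is a universal constant $C$ with the following property. For every set $X$ of $n\ge2$ points in an Alexandrov space of curvature at least $\kappa\le0$, some map $F$ into Hilbert space satisfies*
$$
\frac{d(x,y)}{\sqrt{\zeta(\kappa,d(x,y))}}\le\|F(x)-F(y)\|\le C\sqrt{\log n}\;d(x,y)\qquad\text{for all }x,y\in X.
$$
*In particular, if $X$ has diameter at most $D$, then $c_2(X)\le C\sqrt{\zeta(\kappa,D)\log n}$.*

*Proof.* By Corollary 6 and Theorem 11, the metric $\sqrt{\varphi\circ d}$ embeds with distortion at most $C\sqrt{\log n}$. Now apply (6). ∎

**Corollary 13.**

1. *Every $n$-point subset of $\mathcal P_2(\mathbb R^k)$ has Euclidean distortion $O(\sqrt{\log n})$, uniformly in $k$. This is optimal for each $k\ge3$.*
2. *For $2\le p<\infty$, every $n$-point subset of $L_p$ or of the Schatten class $S_p$ has Euclidean distortion $O(\sqrt{p\log n})$.*

*Proof.* The space $\mathcal P_2(\mathbb R^k)$ is complete, geodesic and nonnegatively curved (Ambrosio et al., 2008, Chapter 7), so Theorem 12 applies. The lower bound is that of Andoni et al. (2018).

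The spaces $L_p$ and $S_p$ are 2-uniformly smooth with constant $\sqrt{p-1}$ (Ball et al., 1994). The Markov type 2 constant of a normed space is at most a universal multiple of its 2-smoothness constant (Naor et al., 2006). Now apply Theorem 11. ∎

An embedding of nearly optimal distortion can be computed from the pairwise distances by semidefinite programming (Linial et al., 1995). All these bounds are therefore attained in polynomial time.

## 4 Extremal Examples

We now show that the dependence on $\zeta$ and $n$ is jointly optimal. The examples place an expander in a manifold so that distinct edges point in orthogonal directions. In the flat case this yields the square root of the graph metric, as in Andoni et al. (2018). The hyperbolic case is a finite-dimensional variant of the tree embeddings of Burger et al. (2005).

**Theorem 14.** *For all $n\ge2$, $\kappa\le0$ and $D>0$, there is a complete Riemannian manifold of constant curvature $0$ or $\kappa$ containing a set $X$ of at most $n$ points and diameter at most $D$ with*
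$$
c_2(X)=\Omega\Big(\sqrt{\min\{\zeta(\kappa,D),\log n\}\cdot\log n}\Big).
$$

The proof uses a standard local-to-global estimate (Gromov, 1987), which we prove in Appendix A for completeness.

**Lemma 15.** *There is a universal $\ell_0\ge4$ with the following property. Let $\ell\ge\ell_0$, and let $z_0,\dots,z_J$ be points in a hyperbolic space of curvature $-1$ and any dimension. If $\ell\le d(z_i,z_{i+1})\le\ell+1$ and $d(z_{i-1},z_{i+1})\ge2\ell$ for all applicable $i$, then $d(z_0,z_J)\ge J\ell/2$.*

*Proof of Theorem 14.* Since $c_2\ge1$, we may assume that $n$ exceeds any fixed constant.

**The graph.** Take a connected 6-regular Ramanujan graph $(V,E)$ of Lubotzky et al. (1988) with $\sqrt n\le|V|\le n$. For universal constants $0<c_0\le1\le C_0$, its girth is at least $c_0\log n$ and its diameter is at most $C_0\log n$. Call a pair of vertices *far* if its graph distance is at least $c_0\log n$. The degree is bounded, so after decreasing $c_0$, at least half of all pairs are far.

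The second largest eigenvalue is at most $2\sqrt5$, and $1-2\sqrt5/6>1/4$. Hence every Hilbert-valued map $F$ on $V$ satisfies
$$
\frac1{|V|^2}\sum_{x,y}\|F(x)-F(y)\|^2\le\frac4{|E|}\sum_{\{x,y\}\in E}\|F(x)-F(y)\|^2.
$$
Suppose that a map $p$ from $V$ to a metric space sends adjacent vertices to distance at most $\tau$, and far pairs to distance at least $\Lambda$. Composing $p$ with a map satisfying (1) gives $\Lambda^2/2\le4\alpha^2\tau^2$. Therefore
$$
c_2(p(V))\ge\frac{\Lambda}{3\tau}. \tag{13}
$$
Orient the edges, fix a base vertex, and set $D_0=8C_0\ell_0/c_0$.

**Flat case: $\lambda D\le D_0$.** Here $\zeta(\kappa,D)\le1+D_0$. Consider the flat manifold obtained from $\mathbb R^E$ by dividing out the discrete subgroup of integer circulations. Let $p(x)$ be the class of the signed edge vector of any walk from the base vertex to $x$.

Then $d(p(x),p(y))^2$ is the least squared norm of an integer unit flow from $x$ to $y$. The support of such a flow contains a path from $x$ to $y$, and a shortest path is itself such a flow. So this minimum equals the graph distance. By (13), $c_2(p(V))\ge\frac13\sqrt{c_0\log n}$. Rescaling the manifold makes the diameter of $p(V)$ at most $D$.

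**Hyperbolic case: $\lambda D>D_0$.** Rescale so that $\kappa=-1$. Let $D'=\min\{D,\log n\}$, which is at least $D_0$ for large $n$. Put
$$
s=\frac{D'}{2C_0\log n},\qquad m=\Big\lfloor\frac{c_0}3\log n\Big\rfloor\ge\frac{c_0}4\log n,\qquad\ell=sm\ge\frac{c_0D'}{8C_0}\ge\ell_0.
$$
Define $\tau>0$ by $\cosh\tau=e^s$. Since $s\le1$, we have $\tau^2/2\le e^s-1\le2s$, so $\tau\le2\sqrt s$.

Let $\mathbb H$ be the hyperboloid model in $\mathbb R\oplus\mathbb R^E$, with origin $o=(1,0)$. For an edge $e$, let $T_e$ be the isometry that acts by
$$
\begin{pmatrix}\cosh\tau&\sinh\tau\\ \sinh\tau&\cosh\tau\end{pmatrix}
$$
on the coordinates $0$ and $e$ and fixes the others. The reversed edge acts by $T_e^{-1}$. For a walk $\omega=e_1\cdots e_N$, put $T_\omega=T_{e_1}\cdots T_{e_N}$.

Suppose that $\omega$ uses no edge twice. When the factors are applied to $o$ in turn, each acts on a vector whose coordinate at that edge is zero. Each factor therefore multiplies coordinate $0$ by $\cosh\tau$. Thus $\cosh d(o,T_\omega o)=e^{sN}$, and
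$$
sN\le d(o,T_\omega o)\le sN+1. \tag{14}
$$

Now let $\omega$ be any non-backtracking walk of length $N$, and let $J=\lfloor N/m\rfloor$. For $0\le i\le J$, let $z_i=T_{\omega_i}o$, where $\omega_i$ consists of the first $im$ edges of $\omega$. Since $2m$ is less than the girth, (14) applies to all subwalks of length at most $2m$. So the points $z_i$ satisfy the hypotheses of Lemma 15. The remaining edges, fewer than $m$, move the endpoint by at most $\ell+1$. Consequently
$$
d(o,T_\omega o)\ge\frac{J\ell}2-\ell-1. \tag{15}
$$

The non-backtracking closed walks at the base vertex represent the elements of the fundamental group $\Gamma$ of the graph. This group acts on $\mathbb H$ by $\omega\mapsto T_\omega$. By (15), only finitely many elements move $o$ by less than any given amount, so the action is properly discontinuous. Its stabilizers are finite, hence trivial, because $\Gamma$ is a free group. Thus $\Gamma\backslash\mathbb H$ is a complete manifold of curvature $-1$.

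Let $p(x)$ be the orbit of $T_\omega o$, where $\omega$ is any walk from the base vertex to $x$. Then
$$
d(p(x),p(y))=\min\{d(o,T_\omega o):\ \omega\text{ is a non-backtracking walk from }x\text{ to }y\}.
$$
Adjacent vertices are at distance at most $\tau$. Applying (14) to shortest paths shows that $p(V)$ has diameter at most $D'/2+1\le D$. Every walk joining a far pair has $J\ge3$, so by (15) such a pair is at distance at least $\ell/2-1\ge\ell/4$. Finally, (13) gives
$$
c_2(p(V))\ge\frac{\ell}{24\sqrt s}=\frac{m\sqrt s}{24}=\Omega\big(\sqrt{D'\log n}\big).
$$
Since $\zeta(-1,D)\le1+D\le2D$, the theorem follows. ∎

By Corollary 6 and (6), these examples have $M(X)\le\sqrt{\zeta(\kappa,D)}$. So Theorem 11 is also optimal for spaces with Markov constant at most $M$, throughout the range $1\le M\le\sqrt{\log n}$.

## 5 Discussion

Theorems 12 and 14, together with Bourgain's theorem, determine the worst-case Euclidean distortion under a lower curvature bound up to a universal constant. Nonnegative curvature saves a factor of order $\sqrt{\log n}$ over general metrics. Allowing negative curvature costs a factor $\sqrt\zeta$, until that saving is used up. The upper bound has two independent parts: a law of cosines limits the speed of random walks, and slow random walks produce an embedding. The second part uses no curvature, which is why it also applies to normed spaces.

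### 5.1 Future Directions

Our methods leave the following questions unanswered.

- Is $\sqrt{p\log n}$ the right order for subsets of $L_p$ when $2<p\ll\log n$? Our extremal examples are not subsets of $L_p$, and an improvement would have to use more than the Markov constant.
- For $1<p<2$, Andoni et al. (2018) give subsets of $\mathcal P_p(\mathbb R^3)$ with distortion $\Omega((\log n)^{1/p})$. Our argument does not give a matching upper bound, because the duality in Theorem 7 controls only squared distances.
- Andoni et al. (2018) also ask about embeddings in the other direction. Does every $n$-point metric space embed into a nonnegatively curved space with distortion $O(\sqrt{\log n})$? If so, Theorem 12 would split Bourgain's theorem into two steps of equal cost.

## Appendix A. Proofs of Lemmas 8, 9 and 15

**Proof of Lemma 8.** Order the points $z\in X$ by nonincreasing $|B(z,2r)|$. In this order, declare a point a *center* if its distance from every earlier center exceeds $4r$. The balls of radius $2r$ around the centers are disjoint. Each $z$ has a center $\sigma(z)$ within distance $4r$ that is not later than $z$, and a center is assigned to itself.

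Color the centers in order. Give each the least positive integer not used by an earlier center within distance $42r$. Let $\chi_r(z)$ be the color of $\sigma(z)$.

Suppose that $16r\le d(x,y)\le32r$, and let $x'\in B(x,r)$ and $y'\in B(y,r)$. Then $6r\le d(\sigma(x'),\sigma(y'))\le42r$. These centers are therefore distinct and have different colors, which proves the first property.

For the second, let $x'\in B(x,r)$ and $z=\sigma(x')$, so that $d(x,z)\le5r$. The color of $z$ is at most the number of centers within distance $42r$ of $z$ that are not later than $z$. Their balls of radius $2r$ are disjoint and lie in $B(x,49r)$. Each of these balls has at least
$$|B(z,2r)|\ge|B(x',2r)|\ge|B(x,r)|$$
points, and the bound follows. ∎

**Proof of Lemma 9.** The Gaussian kernel is positive definite (Schoenberg, 1938). So there are maps $g_j$ on $X$ with
$$
\langle g_j(x),g_j(y)\rangle=4^j\exp\Big(-\frac{\|f_j(x)-f_j(y)\|^2}{2\cdot4^j}\Big).
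$$
Then $\|g_j(x)\|=2^j$. Since $\frac14\min\{1,s^2\}\le2(1-e^{-s^2/2})\le s^2$, we also have
$$
\tfrac12\min\{2^j,\|f_j(x)-f_j(y)\|\}\le\|g_j(x)-g_j(y)\|\le d(x,y). \tag{16}
$$
Let $\eta:[0,\infty)\to[0,1]$ be 2-Lipschitz, equal to 1 on $[1,2]$, and zero outside $(1/2,4)$. Each map $\psi_j(x)=\eta(2^{-j}R(x))\,g_j(x)$ is 3-Lipschitz. At any point, at most three of these maps are nonzero. Hence $\psi=\frac18\bigoplus_j\psi_j$ has Lipschitz constant at most $3\sqrt6/8<1$.

Suppose that $2^j\le R(x)\le2^{j+1}$. Write $u=g_j(x)$ and $v=g_j(y)$. Then $\psi_j(x)=u$ and $\psi_j(y)=\beta v$ for some $\beta\in[0,1]$. Since $\|u\|=\|v\|$,
$$\|v-\beta v\|=\|u\|-\|\beta v\|\le\|u-\beta v\|.$$
The triangle inequality now gives $\|u-v\|\le2\|u-\beta v\|$. Thus $\|\psi(x)-\psi(y)\|\ge\frac1{16}\|u-v\|$, and (16) completes the proof. ∎

**Proof of Lemma 15.** Write $(x|y)_z=\frac12\big(d(x,z)+d(y,z)-d(x,y)\big)$. Hyperbolic space satisfies Gromov's inequality
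$$
(x|y)_z\ge\min\{(x|u)_z,(u|y)_z\}-\delta.
$$
The constant $\delta$ does not depend on the dimension, because any four points lie in a totally geodesic subspace of dimension at most three. Put $\ell_0=4(1+\delta)$. The hypotheses give $(z_{i-1}|z_{i+1})_{z_i}\le1$.

We claim that $(z_0|z_{i+1})_{z_i}\le1+\delta$ for $0\le i<J$. For $i=0$ the product is zero. If the claim holds for $i-1$, then
$$
(z_0|z_{i-1})_{z_i}=d(z_{i-1},z_i)-(z_0|z_i)_{z_{i-1}}\ge\ell-1-\delta>1+\delta.
$$
On the other hand, Gromov's inequality gives
$$\min\{(z_{i-1}|z_0)_{z_i},(z_0|z_{i+1})_{z_i}\}\le1+\delta.$$
The first term exceeds $1+\delta$, so the claim holds for $i$. Consequently,
$$
d(z_0,z_{i+1})\ge d(z_0,z_i)+\ell-2(1+\delta)\ge d(z_0,z_i)+\ell/2.
$$
Summing over $i$ proves the lemma. ∎
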